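\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,slashed}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{deff}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1:} (\emph{#2})}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\bX}{\mathbf X}
\newcommand{\bN}{\mathbf N}
\newcommand{\dv}{\operatorname{div}_0}

\begin{document}

\title[Local energy decay for linearized gravity]{Local energy decay for linearized gravity: Finite energy perturbations of the Schwarzschild black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}
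\maketitle
\tableofcontents

\section{Introduction}

Let $g$ be the Schwarzschild metric of mass $M>0$, and let $\cP$ be the linearization of the Einstein tensor at $g$. This paper concerns symmetric two-tensors $h$ which solve:
\begin{equation}\label{LinE}
\cP h=T .
\end{equation}
We show that, up to a gauge transformation and a non-radiating part, $h$ obeys the energy bound and the local energy decay estimate of a scalar wave, under the same hypotheses. The data have one square integrable derivative and no additional decay, and the source is not differentiated. The setting is the following:

\begin{deff}[The background]\label{bg}
Write $g=-\Upsilon dv^2+2dvdr+r^2d\omega^2$, where $\Upsilon=1-2M/r$. Fix $0<r_0<r_1<2M$. Fix also a function $t=v-b(r)$ which has space-like level sets in $r\geqslant r_0$ and equals the Schwarzschild time for $r\geqslant 5M/2$. We work on $\mathcal M=\{t\geqslant0,\ r\geqslant r_0\}$. Tensors are measured by their components in the coordinates $(t,x)$, $x=r\omega$, and we set $Dh=(\partial_{t,x}h,\,r^{-1}h)$.
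\end{deff}

With $R$ ranging over dyadic numbers and the measure $dtdx$, put:
\[
\|F\|_{LE}=\sup_R\|r^{-\frac12}F\|_{L^2(R\leqslant r\leqslant 2R)},\qquad
\|F\|_{LE^*}=\sum_R\|r^{\frac12}F\|_{L^2(R\leqslant r\leqslant 2R)},\qquad
w=1+\log_+\frac{M}{|r-3M|}.
\]
The weight $w$ accounts for trapping at the photon sphere. The model estimate, which goes back to \cite{MMTT}, is the one for $\Box_gu=F$:
\begin{equation}\label{model}
\sup_{t\geqslant 0}\|Du(t)\|_{L^2}+\|w^{-1}Du\|_{LE}\lesssim \|Du(0)\|_{L^2}+\|wF\|_{LE^*}.
\end{equation}
Taken literally, \eqref{model} is false for \eqref{LinE}, for two reasons. First, $\cP\cL_\xi g=0$ for every one-form $\xi$. Second, the linearized Kerr metrics are stationary solutions of finite energy. They lie in the range of the projection $h\mapsto\overline h$ onto the tensor spherical harmonics of degree $\ell\leqslant1$.

\subsection{Statement of the main theorem}

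Once these two obstructions are removed, \eqref{model} holds as it stands.

\begin{theorem}[Energy bound and local energy decay for linearized gravity]\label{main}
Let $h$ be a smooth solution of \eqref{LinE} on $\mathcal M$ for which the right side of \eqref{mainest} is finite. Then there is a smooth one-form $\xi$, depending linearly on $h$ and with $\xi=\partial\xi=0$ at $t=0$, such that $h'=h-\overline h-\cL_\xi g$ satisfies in the region $r\geqslant r_1$:
\begin{equation}\label{mainest}
\sup_{t\geqslant0}\|Dh'(t)\|_{L^2}+\|w^{-1}Dh'\|_{LE}\lesssim\|Dh(0)\|_{L^2}+\|wT\|_{LE^*}.
\end{equation}
The implicit constant depends only on the choices in Definition \ref{bg}. In addition, for every $R$:
\begin{equation}\label{conv}
\lim_{t\to\infty}\|Dh'(t)\|_{L^2(r_1\leqslant r\leqslant R)}=0 .
\end{equation}
\end{theorem}

The gauge in Theorem \ref{main} is of Coulomb type in space-time. It cannot be replaced by the harmonic gauge $\nabla^\beta(h_{\alpha\beta}-\frac12g_{\alpha\beta}\operatorname{tr}h)=0$:

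\begin{proposition}[Growth in the harmonic gauge]\label{harm}
There is $c>0$ with the following property. For every $t_1>0$ there is a smooth solution $h\neq0$ of $\cP h=0$ in the harmonic gauge, with $\overline h=0$ and finite energy, such that $\|Dh(t_1)\|_{L^2(r\geqslant r_1)}\geqslant c\,t_1\|Dh(0)\|_{L^2}$.
\end{proposition}

\subsection{The charge equations. Linear stability in the energy space}

The tensor $\overline h$ is found by quadrature. Below $a,b,c$ are indices on the $(t,r)$ plane, whose connection and volume form are $\nabla$ and $\varepsilon$, and $r_a=\nabla_ar$. The indices $A,B$ refer to $\mathbb S^2$.

\begin{proposition}[The charge equations]\label{charges}
Modulo a tensor $\cL_\xi g$, the tensor $\overline h$ is the sum of the following pieces. In each case $T$ stands for the corresponding harmonic of the source.
\begin{enumerate}[i)]
\item (Mass) The tensor $(2r^{-1}m-2\Upsilon\vartheta)dv^2+2\vartheta\,dvdr$, where in $(v,r)$ coordinates:
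\[
\nabla_am=\tfrac12r^2(T_{ab}-g_{ab}T^c_c)r^b,\qquad \partial_r\vartheta=\tfrac12rT_{rr},\qquad \vartheta|_{t=0}=0 .
\]
\item (Angular momentum) For each of the three odd dipoles $X_A$, with $T_{aA}=J_aX_A$, the tensor $2r^2B_aX_A\,dx^adx^A$. Here $B$ is any one-form with $r^4\varepsilon^{ab}\nabla_aB_b=\zeta$, and $\varepsilon_{ab}\nabla^b\zeta=-2r^2J_a$.
\item (Even dipoles) For each of the three even dipoles, the tensor \eqref{dipole} below, which is linear and algebraic in $T$.
\end{enumerate}
The functions $m$ and $\zeta$ are gauge invariant expressions of first order in $h$.
\end{proposition}

If $T=0$ then $m$ and the three functions $\zeta$ are constant. Averaging over $3M\leqslant r\leqslant4M$ at $t=0$ bounds them by $\|Dh(0)\|_{L^2}$. Therefore we have:

\begin{corollary}[Linear stability in the energy space]\label{vac}
Every smooth solution of $\cP h=0$ on $\mathcal M$ with $\|Dh(0)\|_{L^2}<\infty$ has the form $h=h_{Kerr}+\cL_\xi g+h'$ in $r\geqslant r_1$. Here $h_{Kerr}$ is a linearized Kerr metric whose parameters are $O(\|Dh(0)\|_{L^2})$, and $h'$ satisfies \eqref{mainest} with $T=0$ as well as \eqref{conv}.
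\end{corollary}

\begin{remark}
When $T\neq0$ we describe $\overline h$ only through Proposition \ref{charges}, and do not claim \eqref{mainest} for it. Also, the one-form $\xi$ of Theorem \ref{main} is not a causal function of $h$. Its value at $(t,r)$ uses $h$ up to time $t+\epsilon r$, for a small $\epsilon>0$.
\end{remark}

\subsection{Background and further remarks}

Quantitative linear stability of Schwarzschild space was first proved by Dafermos--Holzegel--Rodnianski \cite{DHR}, in a double null gauge. Other gauges are treated in \cite{HKW}, \cite{Jo}, \cite{Hu} and \cite{Be}. For Kerr we refer to \cite{ABBM} and \cite{HHV}, and for the non-linear problem to \cite{DHRT}, \cite{KS} and \cite{Hi26}. These works obtain decay rates, which we do not. However, to our knowledge all their bounds for the metric perturbation require more derivatives of the data than they return, or stronger decay at infinity.

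Estimates without loss are known for the gauge invariant Regge--Wheeler and Zerilli scalars; see \cite{DHR}, \cite{HKW} and \cite{ABW}. The usual formulas lose derivatives twice, once in passing from $(h,T)$ to these scalars and their sources, and again in passing back. At the level of one derivative of $h$ one has Moncrief's positive Hamiltonian \cite{Mo}, the canonical energy of Hollands--Wald \cite{HW}, and the flux bounds of Holzegel \cite{Ho}. These control certain combinations of components. We know of no earlier uniform $\dot H^1\times L^2$ bound for the whole metric perturbation on a black hole, even when $T=0$.

Our method comes from the work of Sterbenz--Tataru \cite{ST} on Maxwell fields. They observed that the wave equation for the spin-zero components has a source $\nabla^aG_a+H$ in which the curl of $G$ is controlled by charge conservation. An elliptic gauge transformation in space-time then removes the derivative from $G$. We find the same structure in the Regge--Wheeler and Zerilli equations, and Section \ref{partII} adapts their argument to it. We also quote their scalar estimate, stated as \eqref{STest} below.

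A Maxwell field is recovered from its spin-zero components by Hodge theory on spheres. For the metric this is not enough, and the main new step is to use the elliptic gauge a second time, on $h$ itself. It is enough to have a crude gauge in which the angular derivatives of $h$, and all first derivatives of $h_{AB}$, are bounded. The Einstein equations then place the whole linearized curvature tensor in $H^{-1}$, and a Coulomb gauge turns this into an $H^1$ bound for $h$.

The reduction to scalars is classical \cite{RW}, \cite{Ze}, \cite{Mo}. We use the covariant formalism of Gerlach--Sengupta \cite{GS}, Sarbach--Tiglio \cite{SaT} and Martel--Poisson \cite{MP}, from which we also take the one-form $Z$ of Section \ref{first}. The multiplier in Step 2 of Section \ref{partI} is related to the bounded frequency currents of \cite{DR}. Proposition \ref{harm} combines Gaussian beams \cite{Sb} with the nilpotent structure of parallel transport at the photon sphere, which was used by Hintz in \cite{Hi17}.

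\subsection{Organization of the paper}

Section \ref{energy} reduces Theorem \ref{main} to the case of vanishing data. Section \ref{first} derives the scalar equations and the crude gauge, and proves Proposition \ref{charges}. Section \ref{coulomb} constructs the Coulomb gauge and deduces the main theorem from a scalar estimate, Theorem \ref{scalar}. That estimate is proved in Sections \ref{partI} and \ref{partII}. The Appendix proves Proposition \ref{harm}.

\subsection{Some notation}

On the $(t,r)$ plane we set $\Box=\nabla^a\nabla_a$. We have $r^ar_a=\Upsilon$ and $\nabla_a\nabla_br=Mr^{-2}g_{ab}$, and $\tau^a=-\varepsilon^{ab}r_b$ is a Killing field. For a harmonic of degree $\ell$ we write:
\[
k=\ell(\ell+1),\qquad \mu=k-2,\qquad \Lambda=\mu+6M/r .
\]
Implicit constants do not depend on $\ell$ unless we say so. Norms of functions $\psi(t,r)$ use the measure $dtdr$, and $D\psi=(\partial_t\psi,\partial_r\psi,\ell r^{-1}\psi)$. If $F$ is a tensor with a single harmonic, then $|F|$ is its $L^2(\mathbb S^2)$ norm. Thus the space-time norms of $F$ are those of the function $r|F|$.

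Fix a small $\theta>0$, depending only on Definition \ref{bg}, and put $r_2=r_1-\theta>r_0$. Cover $\{r\geqslant r_2\}$ in the $(t,r)$ plane by squares $\cB$ with center at radius $R_\cB$ and side $\theta^2R_\cB$, with bounded overlap. We also write $\cB$ for $\cB\times\mathbb S^2$. Let $\chi_\cB$ be a subordinate partition of unity on $r\geqslant r_2$, and let $\tilde\chi_\cB$ equal one on $\cB$ and be supported in $2\cB$. Their derivatives of order $n$ are $O(R_\cB^{-n})$. We use the norms:
\begin{align*}
\|F\|_{\bX}&=\|w^{-1}F\|_{LE(r\geqslant r_2)}+\sup_{t_0\geqslant0}\|r^{-\frac12}F\|_{L^2(r\geqslant r_2,\ |t-t_0|\leqslant\theta r)},\\
\|F\|_{\bN}&=\|r^{\frac12}F\|_{L^2}+\|wF\|_{LE^*(t\geqslant\theta r)} .
\end{align*}
The second term of $\bX$ is a time averaged energy.

Finally, $w^{\pm2}$ are $A_2$ weights on $\mathbb R^2$ and on $\mathbb R^4$. Hence Fourier multipliers with $|\partial^n_\sigma a(\sigma)|\leqslant C_n|\sigma|^{-n}$ are bounded for the norm $\|\varpi\,\cdot\,\|_{L^2}$ when $\varpi=1,w,w^{-1}$, with a bound that is unchanged by rescaling $a$. See \cite[Chapter V]{Stein}.

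\section{Energy Estimates. Removal of the Initial Data}\label{energy}

We need only the following standard consequence of finite speed of propagation.

\begin{lemma}[Dyadic energy estimates]\label{dyadic}
Let $u$ be a vector of functions with $|\Box_gu|\lesssim|F|+r^{-1}|Du|$. If $0\leqslant t-t_0\leqslant20\theta R$, then:
\[
\|Du(t)\|_{L^2(R<r<2R)}\lesssim\|Du(t_0)\|_{L^2(R/2<r<4R)}+\|r^{\frac12}F\|_{L^2(R/2<r<4R)} .
\]
All sets may be intersected with $r\geqslant r_0$, or with $r\geqslant r_2$. For $R\geqslant5M$ the estimate also holds backward in time. The same statements hold for solutions of $(\Box-V)\psi=F$ if $V=kr^{-2}+O(r^{-3})$ and $\ell\geqslant 2$.
\end{lemma}

\begin{proof}
Rescale to $R=1$. Apply the energy identity for $-\nabla t$ on a domain of dependence, with $|u|^2$ added to the energy density, and use Gronwall's inequality. The inner boundary is space-like and its flux has the favorable sign. For the last statement take $u=r^{-1}\psi Y$, with $Y$ a spherical harmonic.
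\end{proof}

This reduces the main theorem to the following one.

\begin{theorem}[Estimates for solutions with vanishing data]\label{reduced}
Let $h$ be a smooth solution of \eqref{LinE} in $\{r\geqslant r_0\}$ with $\overline h=0$, with $h=0$ for $t\leqslant\theta r/2$, and with $\|T\|_\bN<\infty$. Then there is a smooth $\xi$, linear in $h$ and vanishing near $t=0$, such that $h'=h-\cL_\xi g$ satisfies in $r\geqslant r_1$:
\[
\sup_{t\geqslant0}\|Dh'(t)\|_{L^2}+\|w^{-1}Dh'\|_{LE}\lesssim\|T\|_\bN .
\]
If $h$ contains finitely many harmonics, then \eqref{conv} holds.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{reduced} implies Theorem \ref{main}]
The projection $h\mapsto\overline h$ is an average of rotations. It commutes with $\cP$ and is bounded in all our norms, so we may assume $\overline h=0$.

\step{1}{The initial layer} Solve $\Box_g\xi_\alpha=\nabla^\beta(h_{\alpha\beta}-\frac12g_{\alpha\beta}\operatorname{tr}h)$ with zero Cauchy data, and put $h^\circ=h-\cL_\xi g$. At $t=0$ we have $|\partial^2\xi|\lesssim|Dh|$, so that $|Dh^\circ(0)|\lesssim|Dh(0)|$. The tensor $h^\circ$ is in the harmonic gauge, so its components satisfy $|\Box_gh^\circ_{\alpha\beta}|\lesssim|T|+r^{-1}|Dh^\circ|$. Squaring and summing Lemma \ref{dyadic} gives:
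\begin{equation}\label{layer}
\sup_t\|Dh^\circ(t)\|_{L^2(\theta r\geqslant t)}+\|r^{-\frac12}Dh^\circ\|_{L^2(t\leqslant\theta r)}\lesssim\|Dh(0)\|_{L^2}+\|r^{\frac12}T\|_{L^2}.
\end{equation}

\step{2}{Truncation} Let $\chi=\chi(t/r)$ vanish for $t\leqslant\theta r/2$ and equal one for $t\geqslant\theta r$. By \eqref{layer}, the tensor $(1-\chi)h^\circ$ obeys \eqref{mainest} and \eqref{conv}. Extend $\chi h^\circ$ by zero to $t<0$. The tensor $\cP(\chi h^\circ)-\chi T$ is $O(r^{-1}|Dh^\circ|)$ and is supported in $t\leqslant\theta r$. So by \eqref{layer} again, $\|\cP(\chi h^\circ)\|_\bN$ is bounded by the right side of \eqref{mainest}. Theorem \ref{reduced} applied to $\chi h^\circ$ now gives \eqref{mainest}.

\step{3}{Convergence} Split $h$ into its harmonics with $\ell\leqslant L$ and those with $\ell>L$. The first part satisfies \eqref{conv} by Theorem \ref{reduced}. For the second part, the right side of \eqref{mainest} tends to zero as $L\to\infty$, by dominated convergence. Since $h'$ is linear in $h$, \eqref{conv} follows.
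\end{proof}

\section{First Order Formulation of the Equations. Reduction to Spin-Zero Fields}\label{first}

Let $Y$ be a real spherical harmonic of degree $\ell$ with unit $L^2$ norm. Let $\Omega_{AB}$ be the round metric and $\slashed\nabla$ its connection. As in \cite{MP}, put $Y_A=\slashed\nabla_AY$, $Y_{AB}=\slashed\nabla_AY_B+\frac k2\Omega_{AB}Y$, $X_A=-\varepsilon_A{}^BY_B$ and $X_{AB}=\slashed\nabla_{(A}X_{B)}$. The squared $L^2$ norms of $Y_A$ and $X_A$ equal $k$, and those of $Y_{AB}$ and $X_{AB}$ equal $\mu k/2$.

The even one-form $\xi_aYdx^a+r^2fY_Adx^A$ generates the gauge tensor with $ab$, $aA$ and $AB$ components:
\begin{equation}\label{gaugeact}
2\nabla_{(a}\xi_{b)}Y,\qquad(\xi_a+r^2\nabla_af)Y_A,\qquad r^2\big[(2r^{-1}r^a\xi_a-kf)Y\Omega_{AB}+2fY_{AB}\big].
\end{equation}
For the odd one-form $r^2fX_Adx^A$ the components are $0$, $r^2\nabla_af\,X_A$ and $2r^2fX_{AB}$. So for $\ell\geqslant1$ a gauge transformation which is local in $(t,r)$ brings a single harmonic to Regge--Wheeler form:
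\[
h=p_{ab}Y\,dx^adx^b+r^2\varphi Y\,d\omega^2\quad\text{(even)},\qquad h=2r^2B_aX_A\,dx^adx^A\quad\text{(odd)}.
\]
In the even case we write $T_{ab}=Q_{ab}Y$, $T_{aA}=\frac12Q_aY_A$ and $T_{AB}=\frac12(r^2Q^\flat Y\Omega_{AB}+Q^\sharp Y_{AB})$. In the odd case we write $T_{aA}=J_aX_A$ and $T_{AB}=J^\sharp X_{AB}$. For $\ell\geqslant2$ we then have, respectively:
\begin{equation}\label{sizeT}
|T|\approx|Q_{ab}|+\frac\ell r|Q_a|+|Q^\flat|+\frac{\ell^2}{r^2}|Q^\sharp|,\qquad |T|\approx\frac\ell r|J_a|+\frac{\ell^2}{r^2}|J^\sharp| .
\end{equation}

\begin{lemma}[Gradient identities]\label{grad}
Let $\ell\geqslant1$. In the even case set $\tilde Q_{ab}=Q_{ab}-g_{ab}Q^c_c$ and:
\begin{align*}
Z_a&=p_{ab}r^b-r\nabla_a\varphi, & \zeta&=k^{-1}r\,(2r^aZ_a+\Lambda\varphi),\\
E_a&=2k^{-1}r^2\tilde Q_{ab}r^b, & S_{ab}&=2r^2\tilde Q_{ab}+2r\big(r_{(a}Q_{b)}-g_{ab}r^cQ_c\big).
\end{align*}
Then:
\begin{gather}
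Z=E-d\zeta,\qquad \varepsilon^{ab}\nabla_aE_b=\tau^aQ_a,\label{E1}\\
\Lambda p_{ab}+2r^{-1}\nabla_{(a}(r^2Z_{b)})+\mu\varphi g_{ab}=S_{ab}.\label{E2}
\end{gather}
If $\ell\geqslant2$, then also $p^c_c=-Q^\sharp$. In the odd case set $\zeta=r^4\varepsilon^{ab}\nabla_aB_b$. Then:
\begin{equation}\label{O1}
\mu r^2B_a=\varepsilon_{ab}\nabla^b\zeta+2r^2J_a,\qquad\nabla^a(r^2J_a)=\tfrac12\mu J^\sharp .
\end{equation}
\end{lemma}

\begin{proof}
\step{1}{The field equations} The odd field equation and Bianchi identity \cite[(5.8), (5.12)]{MP} read $\nabla^b\big(r^4(\nabla_aB_b-\nabla_bB_a)\big)+\mu r^2B_a=2r^2J_a$ and $\nabla^a(r^2J_a)=\frac12\mu J^\sharp$. This is \eqref{O1}.

For the even case let $\mathfrak m=\frac r2(1-r^ar_a)$. Let $\delta$ denote the variation under $\delta g_{ab}=p_{ab}$, $\delta r=r\varphi/2$, and write $p=p^c_c$. The even field equations and Bianchi identity \cite[(4.13), (4.14), (4.16), (4.21)]{MP} are:
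\begin{gather}
\tilde Q_{ab}=-\frac2r\,\delta\Big(\nabla_a\nabla_br-\frac{\mathfrak m}{r^2}g_{ab}\Big)+\frac k{2r^2}(p_{ab}+\varphi g_{ab}),\label{F1}\\
Q_a=\nabla^bp_{ab}-\nabla_ap+r^{-1}r_ap-\nabla_a\varphi,\qquad Q^\sharp=-p,\label{F2}\\
\nabla^b(r^2Q_{ab})=\tfrac12kQ_a+rr_aQ^\flat.\label{F3}
\end{gather}
The first term in \eqref{F1} is the variation of the Einstein tensor of a warped product, with its $(t,r)$ trace subtracted. The second collects the angular derivatives. The equation for $Q^\sharp$ is absent when $\ell=1$.

\step{2}{Proof of \eqref{E1}} From the definition of $\mathfrak m$ we get $4\delta\mathfrak m=2rr^aZ_a+(\Lambda-k)r\varphi$, that is, $k\zeta=4\delta\mathfrak m+kr\varphi$. Every warped product satisfies $\nabla_a\mathfrak m=-rr^b(\nabla_a\nabla_br-\mathfrak mr^{-2}g_{ab})$, and the bracket vanishes on the background. So \eqref{F1} gives:
\begin{equation}\label{massvar}
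4\nabla_a\delta\mathfrak m+k(p_{ab}r^b+\varphi r_a)=2r^2\tilde Q_{ab}r^b .
\end{equation}
Since $p_{ab}r^b+\varphi r_a=Z_a+\nabla_a(r\varphi)$, this is $Z=E-d\zeta$. Next, $\tilde Q_{ab}r^b=\varepsilon_{ac}Q^{cd}\tau_d$ in two dimensions. Hence $\varepsilon^{ab}\nabla_aE_b=2k^{-1}\nabla_c(r^2Q^{cd}\tau_d)$. This equals $\tau^aQ_a$ by \eqref{F3}, because $\tau$ is Killing and $\tau^ar_a=0$.

\step{3}{Proof of \eqref{E2}} Put $W_a=\nabla_ap-\nabla^bp_{ab}$. In two dimensions $\nabla_cp_{ab}-\nabla_ap_{cb}=g_{ab}W_c-g_{cb}W_a$. Inserting this in the variation of the Christoffel symbols gives:
\[
2\delta(\nabla_a\nabla_br)=r_{(a}\nabla_{b)}\varphi-\nabla_{(a}Z_{b)}+Mr^{-2}(p_{ab}+\varphi g_{ab})+g_{ab}r^cW_c-r_{(a}W_{b)} .
\]
By \eqref{F2} we have $W_a=r^{-1}r_ap-\nabla_a\varphi-Q_a$. After this substitution, eliminate $\nabla\varphi$ using $r\nabla_a\varphi=p_{ab}r^b-Z_a$ and the two-dimensional identity:
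\[
2r_{(a}p_{b)c}r^c-g_{ab}p_{cd}r^cr^d=\Upsilon p_{ab}+p\,(r_ar_b-\Upsilon g_{ab}).
\]
The terms containing $p$ cancel. With the formula for $\delta\mathfrak m$ from Step 2 we arrive at:
\[
2\delta\Big(\nabla_a\nabla_br-\frac{\mathfrak m}{r^2}g_{ab}\Big)=\Big(\frac\Upsilon r-\frac M{r^2}\Big)p_{ab}-\frac1{r^2}\nabla_{(a}(r^2Z_{b)})+\frac\varphi rg_{ab}+r_{(a}Q_{b)}-g_{ab}r^cQ_c .
\]
Now \eqref{E2} follows from \eqref{F1}, because $k-2\Upsilon+2M/r=\Lambda$.
\end{proof}

\subsection{The spin-zero equations and the crude gauge}

We write $h_{\tan}$ for the restriction of $h$ to the spheres, regarded as a tensor on space-time.

\begin{proposition}[Reduction to spin-zero fields]\label{spin0}
Let $h$ be a single harmonic of either parity, with $\ell\geqslant2$. There are functions $\psi,H$ and a one-form $G$ on the $(t,r)$ plane, and a tensor $h^{(1)}=h-\cL_\xi g$, such that:
\begin{gather}
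(\Box-V)\psi=\nabla^aG_a+H,\qquad \ell r^{-1}|G|+|dG|+|H|\lesssim r|T|,\label{master}\\
\ell r^{-1}|h^{(1)}|+|\partial h^{(1)}_{\tan}|\lesssim r^{-1}|D\psi|+r|T| .\label{crude}
\end{gather}
The quantities $\psi,G,H,\xi$ are obtained from $h$ by linear differential operators in $(t,r)$ whose coefficients grow at most polynomially in $\ell$. The potential $V(r)$ is smooth and satisfies:
\begin{equation}\label{V}
V=kr^{-2}+O(r^{-3})\ \text{ for }r\geqslant r_0,\qquad V\geqslant\tfrac12kr^{-2}\ \text{ for }r\geqslant2M .
\end{equation}
\end{proposition}

\begin{proof}
We start from the Regge--Wheeler gauge. We will use the identity $\rho\nabla^a(\rho^{-2}\nabla_a(\rho\psi))=\Box\psi-\rho\,\Box(\rho^{-1})\psi$.

\step{1}{Odd parity} Dividing the first equation in \eqref{O1} by $r^2$ and taking the curl gives:
\[
\nabla^a(r^{-2}\nabla_a\zeta)-\mu r^{-4}\zeta=-2\varepsilon^{ab}\nabla_aJ_b .
\]
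So $\psi=\zeta/r$ solves the equation in \eqref{master} with:
\[
V=kr^{-2}-6Mr^{-3},\qquad G_a=-2r\varepsilon_{ab}J^b,\qquad H=2\varepsilon^{ab}r_aJ_b .
\]
The curl of $G$ is a multiple of $\nabla^a(rJ_a)$. Hence the bounds in \eqref{master} follow from \eqref{O1} and \eqref{sizeT}, and \eqref{V} holds since $k\geqslant6$. We take for $h^{(1)}$ the Regge--Wheeler form itself. Then $h^{(1)}_{\tan}=0$ and $\ell r^{-1}|h^{(1)}|\approx\ell^2|B|\lesssim r^{-2}|\nabla\zeta|+|J|$, which gives \eqref{crude}.

\step{2}{The even wave equation} Take the trace of \eqref{E2}, and substitute $p^c_c=-Q^\sharp$ and $\varphi=\Lambda^{-1}(kr^{-1}\zeta-2r^aZ_a)$. This gives:
\[
\nabla^a(\Lambda^{-2}Z_a)+\frac{\mu k}{r^2\Lambda^3}\zeta=-\frac{U}{2r\Lambda^2},\qquad U=2r^2Q^c_c+2rr^aQ_a-\Lambda Q^\sharp .
\]
Put $\rho=\Lambda/k$, so that $\rho\approx1$ and $|\nabla\rho|\lesssim r^{-2}$. By \eqref{E1}, $\psi=\zeta/\rho$ solves the equation in \eqref{master} with:
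\[
V=\frac{\mu k}{r^2\Lambda}+\Lambda\,\Box(\Lambda^{-1}),\qquad G=\rho^{-1}E,\qquad H=\frac{U}{2r\rho}-\rho^{-2}E^a\nabla_a\rho .
\]
By \eqref{sizeT} and \eqref{E1} we have $|E|\lesssim\ell^{-2}r^2|T|$, $|dE|\lesssim r|T|$ and $|U|\lesssim r^2|T|$. This proves the bounds in \eqref{master}.

The first statement in \eqref{V} is immediate. For the second, note that $\Lambda\Box(\Lambda^{-1})\geqslant-\Lambda^{-1}\Box\Lambda$ when $r\geqslant2M$. Also $r^2\Box\Lambda=12z(1-3z)\leqslant1$, where $z=M/r$. Therefore $r^2V\geqslant(\mu k-1)/(\mu+3)\geqslant k/2$.

\step{3}{The even crude gauge} Add to $h$ the gauge tensor \eqref{gaugeact} with $\xi_a=r\Lambda^{-1}Z_a$ and $f=0$. Since $(r\Lambda)'=\mu$, equation \eqref{E2} shows that the derivatives of $Z$ cancel. The result is:
\begin{equation}\label{h1}
\begin{gathered}
h^{(1)}_{ab}=\big(\Lambda^{-1}S_{ab}-2\mu\Lambda^{-2}r_{(a}Z_{b)}-\mu\Lambda^{-1}\varphi g_{ab}\big)Y,\\
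h^{(1)}_{aA}=r\Lambda^{-1}Z_aY_A,\qquad h^{(1)}_{AB}=kr\Lambda^{-1}\zeta\,Y\Omega_{AB}=r\psi\,Y\Omega_{AB}.
\end{gathered}
\end{equation}
We have $|Z|\lesssim|D\psi|+r^2|T|$, $|S|\lesssim r^2|T|$ and $|\varphi|\lesssim r^{-1}|\psi|+\ell^{-2}|Z|$. Hence $|h^{(1)}|\lesssim\ell^{-1}(|D\psi|+r^2|T|)$. The tensor $h^{(1)}_{\tan}$ is $r^{-1}\psi Y$ times the induced metric of the spheres. This proves \eqref{crude}.
\end{proof}

\subsection{Proof of Proposition \ref{charges}}

For $\ell=0$ use the coordinates $(v,r)$. Choose $\xi^r$ to remove $h_{AB}$. Then choose $\xi^v$ to remove $h_{rr}$, by integrating along the lines $v=const$. The result has the form stated in i), with $m=\delta\mathfrak m$. The residual freedom $\xi^v=\xi^v(v)$ changes $\vartheta$ by $\partial_v\xi^v$, so we may arrange that $\vartheta|_{t=0}=0$. The two equations are \eqref{massvar} and the $rr$ component of \eqref{F1}, with $k=0$. The function $m$ is gauge invariant because $\mathfrak m$ is constant on the background.

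Part ii) is \eqref{O1} with $\mu=0$, since gauge transformations change $B$ by an arbitrary exact form.

For an even dipole, the derivation of \eqref{h1} remains valid with $\mu=0$ and $r\Lambda=6M$. Add to \eqref{h1} the gauge tensor \eqref{gaugeact} with $\xi_a=0$ and $f=\zeta/6M$. By \eqref{E1} this leaves:
\begin{equation}\label{dipole}
h_{ab}=\frac r{6M}S_{ab}Y,\qquad h_{aA}=\frac{r^2}{6M}E_aY_A,\qquad h_{AB}=0 .
\end{equation}
This proves iii). \qed

\section{The Space-Time Coulomb Gauge. Proof of the Main Theorem}\label{coulomb}

Theorem \ref{reduced} follows from two results. The first is the scalar estimate, whose proof occupies the next two sections.

\begin{theorem}[Spin-zero estimates with divergence sources]\label{scalar}
Let $\ell\geqslant2$ and let $V$ be as in Proposition \ref{spin0}. Suppose that $(\Box-V)\psi=\nabla^aG_a+H$ in $r\geqslant r_0$, and that $\psi,G,H$ are smooth and vanish for $t\leqslant\theta r/2$. Then:
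\begin{equation}\label{scalarest}
\|D\psi\|_\bX\lesssim\|(\ell r^{-1}G,\,dG,\,H)\|_\bN .
\end{equation}
If the right side is finite, then also $D\psi\in L^2(r_2\leqslant r\leqslant R)$ for every $R$, with a bound that may depend on $\ell$.
\end{theorem}

The second result recovers the derivatives which are missing from \eqref{crude}. Let $\slashed\partial$ be the gradient of Cartesian components along the spheres, and set:
\[
\cA[h]=\big(r^{-1}h,\ \slashed\partial h,\ \partial h_{\tan},\ r\,\cP h\big).
\]

\begin{proposition}[The Coulomb gauge]\label{gauge}
There is a linear map $\cG h=h-\cL_\xi g$ on smooth tensors, with $\xi|_\cB$ depending only on $h|_{C\cB}$, which has the following properties. For every square $\cB$ that meets $r\geqslant r_1$, and for $\varpi=1,w^{-1}$:
\begin{align}
\|\varpi D(\cG^2h)\|_{L^2(\cB)}&\lesssim\|\varpi\cA[h]\|_{L^2(C\cB)},\label{Ga}\\
\sup_t\|D(\cG^2h)(t)\|_{L^2(\cB\cap\{t=const\})}&\lesssim\|r^{-\frac12}\cA[h]\|_{L^2(C\cB)} .\label{Gb}
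\end{align}
Here $C$ is an absolute constant.
\end{proposition}

\begin{proof}[Proof that Theorem \ref{scalar} and Proposition \ref{gauge} imply Theorem \ref{reduced}]
Apply Proposition \ref{spin0} to each harmonic $h_Y$ of $h$, of either parity, and sum. The sums converge in $C^\infty$. They give a tensor $h^{(1)}$ which is gauge equivalent to $h$, and the gauge one-form vanishes for $t\leqslant\theta r/2$.

Lie derivatives along rotations have size $O(\ell)$ on a harmonic of degree $\ell$. So orthogonality, \eqref{crude}, \eqref{scalarest} and \eqref{master} give:
\[
\|\cA[h^{(1)}]\|_\bX^2\lesssim\sum_Y\big(\|D\psi_Y\|_\bX^2+\|r^{\frac12}T_Y\|_{L^2}^2\big)\lesssim\sum_Y\|T_Y\|^2_\bN\lesssim\|T\|_\bN^2 .
\]
The last step is Minkowski's inequality for the dyadic sum in $LE^*$.

Now put $h'=\cG^2h^{(1)}$. Since the squares have side $\theta^2R_\cB$, the total gauge one-form vanishes near $t=0$. Square \eqref{Ga} with $\varpi=w^{-1}$ and sum over the squares meeting a dyadic shell. This bounds $\|w^{-1}Dh'\|_{LE}$. Next square \eqref{Gb} and sum over the squares meeting $\{t=t_0\}$. Their dilates $C\cB$ lie in $\{r\geqslant r_2,\ |t-t_0|\leqslant\theta r\}$, so this bounds $\|Dh'(t_0)\|_{L^2}$.

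Finally, suppose there are finitely many harmonics. By the last statement of Theorem \ref{scalar}, $\cA[h^{(1)}]$ is square integrable over $r_2\leqslant r\leqslant 2R$. Thus \eqref{conv} follows from \eqref{Gb}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gauge}]
Near a given square we rescale $(t,x)$ so that $R_\cB=1$. The components of $g$ and $g^{-1}$ then stay in a bounded subset of $C^\infty$. Set $(K_0\xi)_{\alpha\beta}=\partial_\alpha\xi_\beta+\partial_\beta\xi_\alpha$, $(\dv h)_\beta=\sum_\alpha\partial_\alpha h_{\alpha\beta}$, and:
\[
\cR(h)_{\alpha\gamma\beta\nu}=\partial_\alpha\partial_\beta h_{\gamma\nu}+\partial_\gamma\partial_\nu h_{\alpha\beta}-\partial_\alpha\partial_\nu h_{\gamma\beta}-\partial_\gamma\partial_\beta h_{\alpha\nu}.
\]

\step{1}{Control of the curvature} Call an expression \emph{admissible} if it has the form $F_0+\partial F_1$ with $|F_0|+|F_1|\lesssim|\cA[h]|$. This class is preserved by multiplication by smooth functions, and it contains $h$ and $\partial h$. We claim that $\cR(h)$ is admissible.

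Use a local frame $e_0=\partial_t$, $e_1=\partial_r$, $e_A$, with $e_A$ tangent to the spheres. Modulo admissible terms, each frame component of $\cR(h)$ is a sum of terms $\pm e_\alpha e_\beta h_{\gamma\nu}$. Suppose at least two of the four indices are angular. Then in each term either one derivative is angular, or $h_{\gamma\nu}$ is a component of $h_{\tan}$. In both cases the term is admissible.

By the symmetries of $\cR$, it remains to treat the components $\cR_{01b\nu}$. Modulo admissible terms, $-\frac12g^{\alpha\beta}\cR_{\alpha\gamma\beta\nu}$ is the linearized Ricci tensor, which is $O(|\cP h|)$. The metric is block diagonal in our frame, and $g^{AB}\cR_{AcB\nu}$ has two angular indices. Hence $g^{ab}\cR_{acb\nu}$ is admissible. But $\cR_{acb\nu}$ is a nonzero multiple of $\varepsilon_{ac}\cR_{01b\nu}$, and the matrix $g^{ab}\varepsilon_{ac}$ is invertible. This proves the claim.

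\step{2}{Construction of $\cG$ and proof of \eqref{Ga}} Put $f=\chi_\cB h$. Let $\sigma\in\mathbb R^4$ be the Fourier variable, with the Euclidean inner product, and let $\pi=1-|\sigma|^{-2}\sigma\otimes\sigma$. Take an even function $\phi\in C_c^\infty(\mathbb R^4)$ equal to one near the origin, and define:
\[
\hat\xi_\cB=-i(1-\phi)\Big(\frac{\hat f\sigma}{|\sigma|^2}-\frac{\sigma\cdot\hat f\sigma}{2|\sigma|^4}\,\sigma\Big).
\]
Then $f'=f-K_0\xi_\cB$ satisfies:
\begin{equation}\label{proj}
\widehat{f'}=\phi\hat f+(1-\phi)\,\pi\hat f\pi,\qquad(\pi\hat f\pi)_{\gamma\nu}=-|\sigma|^{-4}\sum_{\alpha,\beta}\sigma_\alpha\sigma_\beta\,\widehat{\cR(f)}_{\alpha\gamma\beta\nu}.
\end{equation}
By Step 1, $\cR(f)=F_0+\partial F_1$ with $F_0,F_1$ supported in $\cB$ and of size $O(|\cA[h]|)$. The weighted multiplier bound therefore gives:
\[
\|\varpi(f',\partial f',\xi_\cB,\partial\xi_\cB)\|_{L^2}\lesssim\|\varpi\cA[h]\|_{L^2(\cB)} .
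\]
Undo the scaling, and define $\cG$ by $\xi=\sum_\cB\tilde\chi_\cB\xi_\cB$. In $r\geqslant r_2$, the tensor $\cG h$ is the sum over $\cB$ of:
\begin{equation}\label{piece}
f-\cL_{\tilde\chi_\cB\xi_\cB}g=\tilde\chi_\cB f'+a_\cB\xi_\cB .
\end{equation}
Here $a_\cB$ is supported in $2\cB$, and it is bounded in $C^\infty$ after rescaling. This proves \eqref{Ga} with $\cG$ in place of $\cG^2$. Since $\cP\cG h=\cP h$, we have $|\cA[\cG h]|\lesssim|D\cG h|+r|\cP h|$. So the bound can be applied twice, which gives \eqref{Ga}.

\step{3}{Proof of \eqref{Gb}} Let $h''=\cG^2h$ and $\kappa=\|\cA[h]\|_{L^2(C\cB)}$. All norms in this step are taken on fixed dilates of $\cB$, which shrink from one estimate to the next. By Step 2, $\cG h$ and $h''$ are $O(\kappa)$ in $H^1$.

In the second application of $\cG$ the input is therefore $O(\kappa)$ in $H^1$, so each $\xi_\cB$ is $O(\kappa)$ in $H^2$. Moreover, $\dv f'$ has Fourier transform $i\phi\hat f\sigma$ by \eqref{proj}. So \eqref{piece} shows that $\|\dv h''\|_{H^1}\lesssim\kappa$.

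Let $q_\alpha=\nabla^\beta(h''_{\alpha\beta}-\frac12g_{\alpha\beta}\operatorname{tr}h'')$, so that $\|q\|_{L^2}\lesssim\kappa$. With $\Box_g$ acting on components, the linearized Einstein equations read:
\begin{equation}\label{wave}
\Box_gh''=K_0q+O\big(|\cP h|+|\partial h''|+|h''|\big).
\end{equation}
Apply $\dv$ to \eqref{wave}. The term $\Box_g\dv h''$, the commutator $[\dv,\Box_g]h''$ and the divergence of the error are all $O(\kappa)$ in $H^{-1}$. Hence so is $\dv K_0q$. The operator $\dv K_0$ is elliptic on $\mathbb R^4$, so $\|q\|_{H^1}\lesssim\kappa$. Returning to \eqref{wave} we get $\|\Box_gh''\|_{L^2}\lesssim\kappa$. The energy inequality for $\tilde\chi_\cB h''$ now gives \eqref{Gb}.
\end{proof}

\section{Local Energy Decay for Spin-Zero Fields Part I: A Preliminary Estimate}\label{partI}

We first treat sources which carry no derivative.

\begin{theorem}[Local energy decay for $\Box-V$]\label{prelim}
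Let $\ell\geqslant2$, and let $V(r)$ be as in Proposition \ref{spin0}. If $(\Box-V)\psi=F_1+F_2$ in $\{t\geqslant0,\ r\geqslant r_2\}$, then:
\[
\sup_t\|D\psi(t)\|_{L^2}+\|\partial_r\psi\|_{LE}+\|w^{-1}D\psi\|_{LE}\lesssim\|D\psi(0)\|_{L^2}+\|wF_1\|_{LE^*}+\|F_2\|_{L^1L^2}.
\]
\end{theorem}

We use the estimate for the operator $\Box+r^{-2}\slashed\Delta$ proved in \cite[Section 5]{ST}. For a single harmonic it states that, on $[0,t_1]\times\{r\geqslant r_2\}$ and uniformly in $t_1$ and $\ell$:
\begin{equation}\label{STest}
\|\partial_r\psi\|_{LE}+\|w^{-1}D\psi\|_{LE}\lesssim\|D\psi(0)\|_{L^2}+\|w(\Box-kr^{-2})\psi\|_{LE^*}.
\end{equation}
It requires $\partial_t$ and $\partial_r$ to be orthogonal at $r=3M$, which holds for our choice of $t$.

\begin{proof}[Proof of Theorem \ref{prelim}]
By Duhamel's principle we may take $F_2=0$. Write $F=F_1$ and $A=\|D\psi(0)\|_{L^2}+\|wF\|_{LE^*}$. Fix $t_1$ and a small $\eta>0$. Let $\cK$ be the left side of \eqref{STest} taken over $[0,t_1]\times\{r\geqslant2M-\eta\}$. It is finite if $A$ is, by the energy inequality. All time integrals below are over $[0,t_1]$.

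\step{1}{Large $\ell$} A source supported in $r<2M-\eta$ does not influence $r\geqslant2M-\eta$. So \eqref{STest} and \eqref{V} give, uniformly in $\eta$:
\[
\cK\lesssim A+\|wr^{-3}\psi\|_{LE^*(r\geqslant2M-\eta)} .
\]
The one-dimensional Sobolev inequality gives $\int\sup_{2M-\eta\leqslant r\leqslant4M}|\psi|^2dt\lesssim\cK^2$. Hence the regions $|r-2M|<\eta$ and $|r-3M|<\eta$ contribute $O(\eta^{1/4}\cK)$ to the last term. The region $r>\eta^{-1}$ contributes $O(\eta\cK)$. We fix $\eta$ small enough to absorb these errors, and obtain:
\begin{equation}\label{compact}
\cK\lesssim A+\|\psi\|_{L^2(r\in I)},
\end{equation}
where $I$ is a fixed compact subset of $(2M,\infty)\setminus\{3M\}$. The last term is $O(\ell^{-1}\cK)$. So $\cK\lesssim A$ for all but finitely many $\ell$.

\step{2}{Bounded $\ell$} In this step constants may depend on $\ell$. Let $u(r)$ be the solution of $(\Upsilon u')'=Vu$ which is smooth at $r=2M$ and equals one there. By \eqref{V}, $\Upsilon u'=\int_{2M}^rVu$ is positive and increasing for $r>2M$. So $u\gtrsim r$, which in turn gives $u'\gtrsim\log r$ for large $r$. In particular $u(r)/r\to\infty$. The function $y=\Upsilon u'/u$ satisfies $y'=V-\Upsilon^{-1}y^2\leqslant V-y^2$, and therefore $0<y\lesssim r^{-1}$.

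In $r>2M$ let $s$ be the Schwarzschild time and $r_*$ the tortoise coordinate. Put:
\[
\phi=\psi/u,\qquad\phi_\pm=u(\partial_s\pm\partial_{r_*})\phi=(\partial_s\pm\partial_{r_*})\psi\mp y\psi .
\]
Then $|\phi_+|\lesssim|D\psi|$ and $|\phi_-|\lesssim\Upsilon|D\psi|$. The equation becomes:
\[
(\partial_s\mp\partial_{r_*})\phi_\pm=\mp y\phi_\mp-\Upsilon F .
\]
With the weights $a_\pm=1\mp u^{-3}\in[0,2]$ this gives:
\begin{multline*}
(\partial_s-\partial_{r_*})(a_+\phi_+^2)+(\partial_s+\partial_{r_*})(a_-\phi_-^2)+yu^{-3}\big(3\phi_+^2+3\phi_-^2-4\phi_+\phi_-\big)\\
=-2\Upsilon F(a_+\phi_++a_-\phi_-).
\end{multline*}
Integrate over $\{0\leqslant t\leqslant t_1,\ r>2M\}$ against $ds\,dr_*=\Upsilon^{-1}dt\,dr$. The current is future causal, so its fluxes through $t=t_1$ and through the horizon are non-negative. Its flux through $t=0$ is $O(A^2)$. Therefore:
\[
\iint u^{-4}u'\,(\phi_+^2+\phi_-^2)\,dtdr\lesssim A^2+A\cK .
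\]
This bounds $\partial_r\phi$ in $L^2$ on every compact range of $r>2M$. Now integrate $\partial_r\phi$ inward from $R<r<2R$, for large $R$. We get:
\[
\|\psi\|_{L^2(r\in I)}\leqslant CR^{-\frac12}\|\phi\|_{L^2(R<r<2R)}+C_R(A^2+A\cK)^{\frac12}\leqslant C\frac R{u(R)}\cK+C_R(A^2+A\cK)^{\frac12},
\]
where $C$ is independent of $R$. Taking $R$ large and using \eqref{compact} gives $\cK\lesssim A$.

\step{3}{The interior and the energy} Use the energy identity for $\Box-kr^{-2}$ with the multiplier $-\chi(r)e^{Cr}\nabla t$. Here $\chi\geqslant0$ equals one for $r\leqslant9M/4$ and vanishes for $r\geqslant5M/2$. In $r\leqslant2M-\eta$ the form $dr$ is time-like, so for large $C$ the bulk term there is coercive and absorbs the errors. On the rest of the support of $\chi$ the errors are $O(\cK^2+A^2)$. Hence:
\[
\|D\psi\|_{L^2(r\leqslant2M-\eta)}+\sup_t\|D\psi(t)\|_{L^2(r\leqslant9M/4)}\lesssim A .
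\]
Finally use the multiplier $\partial_t$ for $\Box-V$ in $r\geqslant2M$. By \eqref{V} the resulting energy is non-negative, and it controls $\|D\psi(t)\|^2_{L^2(r\geqslant9M/4)}$. The source contributes at most $\|wF\|_{LE^*}\|w^{-1}\partial_t\psi\|_{LE}\lesssim A^2$. Letting $t_1\to\infty$ completes the proof.
\end{proof}

\section{Local Energy Decay for Spin-Zero Fields Part II: Proof of the Main Estimate}\label{partII}

We now prove Theorem \ref{scalar}. Let $A$ be the right side of \eqref{scalarest}. Define $\bN'$ in the same way as $\bN$, but over $r\geqslant r_2$ and with $2\theta$ in place of $\theta$. The derivative is removed from $G$ by the following version of the gauge transformation in \cite[Section 6]{ST}.

\begin{lemma}[Gauge transformation of the source]\label{source}
There is a smooth function $\tilde\psi$, vanishing for $t\leqslant\theta r/4$, such that $G'=G-d\tilde\psi$ satisfies:
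\[
\|(\partial G',\ r^{-1}G',\ \ell r^{-1}D\tilde\psi)\|_{\bN'}\lesssim A .
\]
\end{lemma}

We first use the lemma to prove the theorem.

\begin{proof}[Proof that Lemma \ref{source} implies Theorem \ref{scalar}]
By the lemma, $\|r^{-\frac12}D\tilde\psi\|_{L^2}\lesssim A$. So $\tilde\psi$ satisfies both conclusions of the theorem, and it remains to treat $\psi'=\psi-\tilde\psi$. This function has zero data at $t=0$ and solves:
\[
(\Box-V)\psi'=F:=\nabla^aG'_a+V\tilde\psi+H,\qquad\|F\|_{\bN'}\lesssim A .
\]

\step{1}{Splitting of the source} Use a smooth partition of unity to write $F=F_1+F_2+F_3$. Here $F_1$ is supported in $t\geqslant2\theta r$, and $F_2,F_3$ are supported in $t\leqslant3\theta r$. In addition $r\leqslant40M$ on the support of $F_2$, and $r\geqslant20M$ on the support of $F_3$. Then $\|wF_1\|_{LE^*}+\|F_2\|_{L^1L^2}\lesssim A$.

Let $\psi_3$ be the advanced solution of $(\Box-V)\psi_3=F_3$ in $t\geqslant0$. It is supported in $\{t\leqslant3\theta r,\ r\geqslant10M\}$. On each dyadic shell, apply Lemma \ref{dyadic} backward from the time $12\theta R$. Squaring and summing gives:
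\[
\sup_{t\geqslant0}\|D\psi_3(t)\|_{L^2}+\|r^{-\frac12}D\psi_3\|_{L^2(t\geqslant0)}\lesssim\|r^{\frac12}F_3\|_{L^2}\lesssim A .
\]
Now apply Theorem \ref{prelim} to $\psi'-\psi_3$. We conclude that:
\begin{equation}\label{psiprime}
\sup_t\|D\psi'(t)\|_{L^2}+\|\partial_r\psi'\|_{LE}+\|w^{-1}D\psi'\|_{LE}\lesssim A .
\end{equation}

\step{2}{The time averaged energy} Fix $t_0\geqslant0$. For $R\geqslant5M$, apply Lemma \ref{dyadic} forward and backward from $t_0$. This bounds the norm of $r^{-\frac12}D\psi'$ in $L^2(|t-t_0|\leqslant\theta r,\ R<r<2R)$ by:
\[
\|D\psi'(t_0)\|_{L^2(R/2<r<4R)}+\|r^{\frac12}F\|_{L^2(R/2<r<4R)} .
\]
The squares of these quantities sum to $O(A^2)$. For $r\leqslant10M$ the time interval has bounded length, and we use \eqref{psiprime} directly. This proves \eqref{scalarest}.

\step{3}{Removal of the weight for fixed $\ell$} By \eqref{psiprime} and the one-dimensional Sobolev inequality, $\psi'$ and $\partial_r\psi'$ are square integrable near $r=3M$ over all times. Multiply the equation by $\chi(r)\psi'$, where $\chi$ is a cutoff near $r=3M$, and integrate by parts. This gives:
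\[
\iint\chi|\partial_t\psi'|^2dtdr\lesssim\iint_{\operatorname{supp}\chi}\big(|\partial_r\psi'|^2+\ell^2|\psi'|^2+|F|^2\big)dtdr+\sup_t\|D\psi'(t)\|_{L^2}^2<\infty .
\]
Away from $r=3M$ the weight $w$ is bounded, so the last statement of the theorem follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{source}]
For each square put $f=\chi_\cB G$ and $\lambda=\ell/R_\cB$. With $\sigma$ the Fourier variable of $(t,r)$, define $\psi_\cB$ by $\hat\psi_\cB=-i(\lambda^2+|\sigma|^2)^{-1}\sigma\cdot\hat f$. Then:
\[
\hat f-\widehat{d\psi_\cB}=\frac{\lambda^2\hat f+\sigma^\perp(\sigma^\perp\cdot\hat f)}{\lambda^2+|\sigma|^2},
\]
and $i\sigma^\perp\cdot\hat f$ is the Fourier transform of the curl of $f$. The symbols $P(\lambda,\sigma)/(\lambda^2+|\sigma|^2)$, with $P$ a quadratic monomial, satisfy the multiplier bounds uniformly in $\lambda$. Also $|df|\lesssim|dG|+\lambda|G|$. So for $\varpi=1,w$ we have:
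\[
\big\|\varpi(\partial,\lambda)(f-d\psi_\cB)\big\|_{L^2}+\lambda\big\|\varpi(\partial,\lambda)\psi_\cB\big\|_{L^2}\lesssim\big\|\varpi(\lambda G,dG)\big\|_{L^2(\cB)} .
\]
Set $\tilde\psi=\sum_\cB\tilde\chi_\cB\psi_\cB$. In $r\geqslant r_2$ we then have:
\[
G'=\sum_\cB\big(\tilde\chi_\cB(f-d\psi_\cB)-\psi_\cB\,d\tilde\chi_\cB\big).
\]
Derivatives of $\tilde\chi_\cB$ cost $R_\cB^{-1}\leqslant\lambda$, so each summand obeys the same bound. Summing the squares of the bounds with $\varpi=1$ gives the $L^2$ part of the $\bN'$ norm. If $2\cB$ meets $t\geqslant2\theta r$, then $\cB$ lies in $t\geqslant\theta r$. Summing over these squares with $\varpi=w$, one dyadic shell at a time, gives the $LE^*$ part. The support statement holds because the squares have side $\theta^2R_\cB$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Appendix: Growth in the Harmonic Gauge}

\begin{proof}[Proof of Proposition \ref{harm}]
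Let $\gamma$ be a circular null geodesic at $r=3M$, parametrized by $t$, and let $e=\sqrt\Upsilon\,\partial_r$. Since $\Upsilon'/2\Upsilon=1/r$ at $r=3M$, we have $\nabla_{\dot\gamma}e=\kappa\dot\gamma$ with $\kappa=\sqrt\Upsilon/r>0$. So $p=e-\kappa t\dot\gamma$ is parallel along $\gamma$, and $|p|\approx1+t$. Extend $p$ to a smooth one-form near $\gamma$.

Fix $t_1$, and let $d$ be the distance to $\gamma$. The Gaussian beam construction \cite{Sb} gives smooth complex functions $a,\Phi$ for $0\leqslant t\leqslant t_1$, with $a$ supported near $\gamma$, such that $a\neq0$, $\operatorname{Im}\Phi=0$ and $\nabla\Phi=\dot\gamma$ on $\gamma$, and:
\[
\operatorname{Im}\Phi\gtrsim d^2,\qquad\langle\nabla\Phi,\nabla\Phi\rangle=O(d^3),\qquad2\langle\nabla\Phi,\nabla a\rangle+a\Box_g\Phi=O(d).
\]
Put $u=\lambda^{-1/4}ae^{i\lambda\Phi}$ and let $\lambda\to\infty$. Then $\|\partial u(0)\|_{L^2}$ has a positive limit, which we normalize to be one. Also $\|\Box_gu(t)\|_{L^2}=O(\lambda^{-1/2})$. By the energy identity for $\partial_t$, we have $\|\partial u(t)\|_{L^2}\approx1$ for large $\lambda$, with constants independent of $t_1$.

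Since $\nabla_{\nabla\Phi}p=O(d)$, the one-form $\lambda^{-1}up$ solves $\Box_g\xi=0$ up to an error which is $O(\lambda^{-1/2})$ in $L^2$ on each time slice, together with its first derivatives. Let $\xi$ be the exact solution with the same Cauchy data. Then $h=\cL_\xi g$ solves $\cP h=0$ and is in the harmonic gauge. By the energy inequality:
\[
\partial h=-\lambda u\,d\Phi\otimes(d\Phi\otimes p+p\otimes d\Phi)+o(1),\qquad r^{-1}h=o(1),
\]
in $L^2$, uniformly for $0\leqslant t\leqslant t_1$. So $\|Dh(t)\|_{L^2}\approx1+t$ for large $\lambda$, with constants independent of $t_1$, and the energy concentrates at $\gamma$.

The azimuthal derivative of $\Phi$ does not vanish near $\gamma$. Integration by parts in the azimuthal angle therefore shows that $\|D\overline h(t)\|_{L^2}=o(1)$. The real or the imaginary part of $h-\overline h$ now has the required properties.
\end{proof}

\end{document}
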